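\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\eps}{\varepsilon}
\newcommand{\sh}{\operatorname{sh}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Packing almost all of the trees in the tree packing conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gy\'arf\'as conjectured in 1976 that $K_n$ can be decomposed into any trees $T_1,\dots,T_n$ with $|T_i|=i$. Janzer and Montgomery proved that the largest $cn$ of these trees can be packed, for some small constant $c>0$. We prove this for every $c<1$ and all large $n$, with no condition on the trees. It follows that the whole sequence packs into a complete graph with $(1+o(1))n$ vertices.
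\end{abstract}

\section{Introduction}

Graphs $F_1,\dots,F_r$ \emph{pack} into $G$ if they can be embedded in $G$ with no edge used twice. Ringel's conjecture, on packing copies of a single tree into a complete graph, is now known for large trees~\cite{MPS,KS}. This paper concerns its counterpart for trees of different sizes, posed by Gy\'arf\'as in 1976 (see~\cite{GL}).

\begin{conjecture}[The tree packing conjecture]\label{conj}
If $T_1,\dots,T_n$ are trees with $|T_i|=i$, then they pack into $K_n$.
\end{conjecture}

Gy\'arf\'as and Lehel~\cite{GL} verified this when at most two of the trees are not stars, and when every tree is a star or a path. Zaks and Liu~\cite{ZL} found another proof in the second case, and Fishburn~\cite{Fish} checked $n\le 9$. A proof of the whole conjecture has been claimed in the preprint~\cite{CCG}. We have not verified that claim and do not use it, and later work (for example~\cite{Cis}) continues to treat the statement as a conjecture.

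For arbitrary trees, progress has come from the two ends of the sequence. Bollob\'as~\cite{Bol} packed the smallest $\lfloor n/\sqrt2\rfloor$ trees, and showed that the Erd\H{o}s--S\'os conjecture would raise this to $\lfloor\sqrt3n/2\rfloor$. That conjecture was proved in 2026 by the model GPT-6 Astra (see~\cite{RS}). At the other end, the largest three trees were packed by Hobbs, Bourgeois and Kasiraj~\cite{HBK}, and the largest five, for large $n$, by \.Zak~\cite{Zak}. Balogh and Palmer~\cite{BP} packed $\Omega(n^{1/4})$ trees after skipping the first. Janzer and Montgomery~\cite{JM} then packed the largest $cn$ trees for a small absolute constant $c>0$, which settled a conjecture of Bollob\'as.

Much more is known if the degrees are restricted. For bounded degree trees, B\"ottcher, Hladk\'y, Piguet and Taraz~\cite{BHPT} proved an approximate form of Conjecture~\ref{conj}, and Joos, Kim, K\"uhn and Osthus~\cite{JKKO} proved the conjecture for large $n$. These results were extended to maximum degree $cn/\log n$ by Ferber and Samotij~\cite{FS} and by Allen, B\"ottcher, Clemens, Hladk\'y, Piguet and Taraz~\cite{ABCHPT}, respectively. Janzer and Montgomery suggested, as a next step, an approximate form that allows linear degrees, or has no degree condition at all.

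We show that the constant in the theorem of Janzer and Montgomery can be any number less than $1$.

\begin{theorem}\label{main}
For every $\eps>0$ the following holds for all sufficiently large $n$. Any trees $T_i$, $\eps n\le i\le n$, with $|T_i|=i$ pack into $K_n$.
\end{theorem}

This also gives the approximate conjecture with no degree condition.

\begin{corollary}
Let $0<\eps<1$, let $n$ be sufficiently large, and let $T_1,\dots,T_n$ be trees with $|T_i|=i$. If any $\lceil\eps n\rceil$ of the trees are omitted, the others pack into $K_n$. All of the trees pack into $K_{\lfloor(1+\eps)n\rfloor}$.
\end{corollary}
\begin{proof}
Match each retained tree with fewer than $\eps n$ vertices to a different omitted tree with at least $\eps n$ vertices, extend it to a tree of that size, and apply Theorem~\ref{main}. The second statement follows from the first, with $\lfloor(1+\eps)n\rfloor$ and $\eps/3$ in place of $n$ and $\eps$.
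\end{proof}

We do not prove Conjecture~\ref{conj} itself. The centre of a spanning star has no edges left for other trees, so adding stars to the end of a sequence does not affect whether it packs. Hence the conjecture for large $n$ is equivalent to the conjecture for all $n$, and removing the last $\eps n$ exceptions would settle every small case as well. A natural intermediate problem is to replace $\eps n$ by an absolute constant.

\section{Proof sketch}

We call the vertices of $K_n$ \emph{hosts}. Picture the edges of $K_n$ as the cells $(i,j)$, $i<j$, of a staircase. Removing the longest column or the longest diagonal leaves a smaller staircase. A column is a star and a diagonal is a union of paths. This is the picture behind the packing of stars and paths by Zaks and Liu~\cite{ZL}.

\medskip\noindent\textbf{A fractional packing.}
A general tree is a mixture of these two. We \emph{pin} a few of its vertices to hosts, so that the rest falls into pieces of bounded size. The edges at pinned vertices will use part of a column, and the edges inside the pieces will use part of a diagonal. A partly used column would spoil the staircase, so we do not index the staircase by hosts. Instead each host has one unit of mass, and the indices are \emph{clusters} of mass drawn from many hosts. A pinned vertex puts into the current column just the mass it needs, and the remaining mass of its host goes to the other end of the staircase.

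To round this fractional packing we need some slack. Call a tree \emph{light} if it is not close to a star. The $i$th largest light tree may omit $i-1$ hosts, of which the staircase forces it to omit only about $i/2$. It can therefore be spread a little more thinly than its size requires. Over the first $\kappa n$ light trees this saves mass $\Omega(\kappa^2n)$, which is slack for all the smaller trees. The saving is paid for with the edges of the $\eps n$ missing trees.

\medskip\noindent\textbf{The first light trees.}
The very first light trees have no slack, and neither do the stars among them, of which there may be nearly $n$. Here we work exactly, in the framework of Janzer and Montgomery~\cite{JM}. The set $W$ of star centres is placed on the left, and each light tree may use one rightward edge at each later centre. Before the $i$th light tree, $W$ can then be split into $i$ cliques of unused edges. The tree may be cut $i-1$ times, each cut being paid for by an omitted host. These ideas, and that of filling gaps with leaves, are from~\cite{JM}. So is the use of a vertex with many leaves on a nearly universal host, which goes back to Havet, Reed, Stein and Wood~\cite{HRSW}.

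The method of~\cite{JM} needs $W$ to be small. We cover a set $W$ almost as large as the tree. We fill the smallest clique using one cut and move the excess into a larger clique, much as in Walker's alias method~\cite{Wal}.

\medskip\noindent\textbf{Paper outline.}
Section~\ref{sec:prelim} contains tree decompositions and rounding tools. In Section~\ref{sec:main} we state two key lemmas and deduce Theorem~\ref{main}. The first, which covers $W$, is proved in Section~\ref{sec:cover}. The second, which rounds fractional packings of forests with arbitrary degrees, is proved in Section~\ref{sec:round}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $|G|$ and $e(G)$ for the numbers of vertices and edges of $G$, and $d_G(v,A)$ for the number of neighbours of $v$ in $A$. In a rooted forest every component has a root. A vertex set is \emph{pendant} if it contains all children of its members. Its \emph{attachments} are the vertices outside it with a child in it. A \emph{connector} of a subtree is a vertex of it with a neighbour outside it.

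When hosts are ordered from left to right, an embedding of a rooted forest is \emph{increasing} if each child lies to the left of its parent. A rooted forest has an increasing embedding into every ordered clique of the same size. We write $(f\otimes f')(u,v)=f(u)f'(v)$. Constants in a hierarchy $x\ll y$ are chosen from right to left. We omit floors and ceilings when they do not matter.

\subsection{Tree decomposition}

\begin{lemma}\label{pendant}
Let $F$ be a rooted forest, and let $0\le m\le|F|$ and $j\ge0$ be integers. Then $F$ has a pendant set with between $(1-2^{-j})m$ and $m$ vertices and at most $j$ attachments.
\end{lemma}
\begin{proof}
If no component has more than $m$ vertices, consider the components. Otherwise take a deepest vertex with at least $m$ proper descendants, and consider the subtrees at its children. Either way these trees have at most $m$ vertices each and at least $m$ in total, so some of them have total size between $m/2$ and $m$. Remove these and repeat, with the shortfall in place of $m$.
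\end{proof}

\begin{lemma}\label{separator}
Let $F$ be a rooted forest with $|F|\le n$, let $U\subset V(F)$ and let $K\ge1$. There is $U'\supset U$ with $|U'|\le2|U|+2n/K$ such that every component of $F-U'$ has at most $K$ vertices, and at most one vertex of $U'$ has its parent in that component.
\end{lemma}
\begin{proof}
Repeatedly add to $U$ a deepest vertex whose remaining subtree has more than $K$ vertices, and delete that subtree. This adds at most $n/K$ vertices. Now close the set under lowest common ancestors, which at most doubles its size. If two vertices of the resulting set $U'$ had parents in one component of $F-U'$, their lowest common ancestor would lie in that component.
\end{proof}

\begin{definition}
Fix $\alpha$ and $n$. A \emph{splitting} of a rooted forest $F$ consists of disjoint vertex sets $Z=Z(F)$ and $Y=Y(F)$ with the following properties. The vertices of $Z$ are \emph{pinned}, and the components of $F-Z-Y$ are \emph{shrubs}.
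\begin{enumerate}[label=\textbf{A\arabic*}]
\item $Z$ contains all the roots and at most $3\alpha n$ other vertices, whose parents lie in $Z\cup Y$.
\item The degrees in $Y$ are at most $1/\alpha$ and sum to at most $2\alpha n$. Each $y\in Y$ has exactly one child in $Z$. Its parent lies in a shrub, but is not the top vertex of that shrub.
\item Each shrub has at most $\alpha^{-2}$ vertices, and at most one vertex of $Y$ has its parent in it.
\end{enumerate}
Let $p(F)$ be the number of edges inside shrubs. For $z\in Z$, let $\sh(z)$ be the number of shrubs whose top vertex is a child of $z$. The \emph{weight} of $z$ is $w(z)=\sh(z)+\alpha^{-1/2}d_F(z,Z\cup Y)$.
\end{definition}

At most $3\alpha n$ edges lie inside $Z\cup Y$, so
\begin{equation}\label{eq:weights}
p(F)+\sum_{z\in Z}\sh(z)\le e(F)\qquad\text{and}\qquad p(F)+\sum_{z\in Z}w(z)\le e(F)+6\sqrt\alpha\,n .
\end{equation}

\begin{lemma}\label{split}
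If $\alpha\le1/6$, then every rooted forest with at most $n$ vertices has a splitting.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{separator} with $U=\emptyset$ and $K=\alpha^{-2}$, and let $Z_0$ consist of $U'$ and the roots. Start with $Z=Z_0$. Consider each of the at most $2\alpha^2n$ components of $F-Z_0$ that contain the parent of a vertex of $Z_0$. Let $x_1\dots x_l$ be the path from its top vertex to that parent. If some $x_j$ with $j\ge3$ has degree at most $1/\alpha$, take the largest such $j$, put $x_j$ in $Y$, and put $x_{j+1},\dots,x_l$ in $Z$. Otherwise put the whole path in $Z$. At most $2\alpha n$ vertices have degree above $1/\alpha$, so $Z$ has at most $6\alpha^2n+2\alpha n$ non-roots. The other properties hold by construction.
\end{proof}

The next lemma finds the part of a light tree that we will embed last.

\begin{lemma}\label{reserve}
Let $1/n\ll\eta\ll1$. Let $T$ be a tree with $4\eta n\le|T|\le n$ and $\ell$ leaves, in which every vertex is adjacent to fewer than $|T|-\eta n$ leaves. Then $T$ has a subtree $S$ with $2\eta n\le e(S)\le3\eta n$ and at most $3/\eta$ connectors, which contains at least $\eta\ell/3$ leaves of $T$ and satisfies one of the following.
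\begin{enumerate}[label=\textbf{B\arabic*}]
\item\label{B1} $S$ contains sets $\Lambda_1,\Lambda_2$, each of at least $\eta n/60$ leaves of $T$, such that no vertex has a neighbour in both.
\item\label{B2} $S$ contains $\eta n/6$ disjoint three-vertex paths, whose vertices have degree $2$ in $T$ and are neither connectors nor neighbours of leaves.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $m=\eta n$. Repeated use of Lemma~\ref{pendant} with $j=1$ splits any subtree of $T$ into at most $2/\eta+1$ edge-disjoint subtrees, or \emph{pieces}. Each has at most $m$ edges, and at most $2/\eta$ vertices lie in more than one piece.

If some vertex $h$ is adjacent to at least $m$ leaves, delete all the leaves at $h$ and split what remains, which has at least $m$ edges. Let $S$ consist of $m$ leaves at $h$ and a connected union of pieces that contains $h$ and has between $m$ and $2m$ edges. If there is no such $h$, split $T$, and extend a piece with the most leaves of $T$ to a connected union $S$ of pieces with between $2m$ and $3m$ edges. In both cases the first assertions hold. Moreover, for every vertex $u$, at least $m$ edges of $S$ do not join $u$ to a leaf of $T$.

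Let $u$ be adjacent to the most leaves of $T$ in $S$. If $S$ contains $m/20$ further leaves of $T$, we obtain \ref{B1} by assigning parents to $\Lambda_1$, starting with $u$, until it has $m/60$ leaves. Otherwise, delete from $S$ the leaves of $T$ at $u$. This gives a tree with at least $m$ edges and at most $m/20+3/\eta+1$ leaves. Remove from it $u$, the connectors of $S$, the vertices of degree other than $2$, and the neighbours of leaves of $T$. We remove at most $m/6$ vertices, and are left with at most $m/6$ paths having at least $5m/6$ vertices in total. These contain $m/6$ disjoint three-vertex paths, giving \ref{B2}.
\end{proof}

\subsection{Results for rounding}
We use K\H{o}nig's edge-colouring theorem, Hall's theorem and McDiarmid's inequality~\cite{McD}. The last says that if changing the $i$th of some independent random variables changes a function of them by at most $c_i$, then the function deviates from its mean by $t$ or more with probability at most $2\exp(-2t^2/\sum c_i^2)$. We also use the following form of the Beck--Fiala theorem~\cite{BF}.

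\begin{lemma}\label{BF}
Suppose that in each column of a real matrix $A$ the absolute values sum to at most $t>0$. Then the entries of any vector $x$ can be rounded up or down to integers so that each entry of $Ax$ changes by at most $t$.
\end{lemma}
\begin{proof}
If $f>0$ entries of $x$ are not integers, then fewer than $f$ rows have absolute sum above $t$ on those entries. Move these entries, preserving those rows, until one becomes an integer, and repeat. Once a row is no longer preserved, it can change by at most $t$ in total.
\end{proof}

The next result is the case of~\cite[Theorem~1.16]{DP} with no forbidden configurations, slightly weakened.

\begin{theorem}[Delcourt and Postle]\label{DP}
Let $1/D\ll\beta,1/K$. Take a hypergraph on $A\cup B$ in which every edge has at most $K$ vertices, exactly one of them in $A$. If the degrees in $A$ are at least $(1+\beta)D$, those in $B$ are at most $D$, and all codegrees are at most $\sqrt D$, then some matching covers $A$.
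\end{theorem}

If the edges of a hypergraph have non-negative weights, the weight of a vertex or a pair of vertices is the total weight of the edges containing it.

\begin{corollary}\label{nibble}
Let $\xi\ll\beta,1/K$. Take a weighted hypergraph on $A\cup B$ in which every edge has between $2$ and $K$ vertices, exactly one of them in $A$. Suppose that vertices in $A$ have weight at least $1-\beta$, vertices in $B$ have weight at most $1-2\beta$, and pairs have weight at most $\xi$. Then some matching covers $A$.
\end{corollary}
\begin{proof}
Divide the weights by $\xi$. By Lemma~\ref{BF}, we can round them to $0$ or $1$ while changing the weight of each vertex and pair by at most $K^2$. Apply Theorem~\ref{DP} with $D=(1-2\beta)/\xi+K^2$ and with $\beta/2$ in place of $\beta$.
\end{proof}

Finally, we need a random matching with short-range dependence. Merging matchings along short alternating paths is an idea of Chekuri, Vondr\'ak and Zenklusen~\cite{CVZ}.

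\begin{lemma}\label{local}
For $0<\beta<1$ and $D=2^q\ge2$ there is $C$ such that every bipartite multigraph of maximum degree at most $D$ has a random matching $\mathcal M$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Each edge lies in $\mathcal M$ with probability between $(1-\beta)/D$ and $1/D$.
\item There are independent random variables, one for each edge, such that whether $e\in\mathcal M$ is determined by those within distance $C$ of $e$.
\item Any vertex set $U$ is left uncovered with probability at least $(\beta/2)^{|U|}$. This remains true given that a specified edge avoiding $U$ lies in $\mathcal M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Split the edges into $D$ matchings and merge them in pairs, in $q$ rounds. The union of two matchings consists of paths and cycles. To merge them, delete each edge independently with probability $\beta/4q$, and then delete all components with more than $C'$ edges. In each remaining component, keep the edges of one of the two matchings, chosen by a fair coin attached to the first edge of the component in some fixed order. If $C'$ is large, each edge survives the round with probability between $(1-\beta/2q)/2$ and $1/2$. Its fate depends only on edges within distance $C'+1$. After the last round, delete each edge independently with probability $\beta/2$. Then (i) and (ii) hold, and this last deletion gives (iii).
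\end{proof}

\section{Proof of Theorem~\ref{main} using the key lemmas}\label{sec:main}

\subsection{The key lemmas}
The first key lemma covers an ordered set with a forest that is only slightly larger. The vertices of $C$ mark the cuts. They will be embedded elsewhere, and their places in $W$ will stay empty.

\begin{lemma}\label{cover}
Let $1/n\ll\delta\ll\theta\ll1$. Let $H$ be a graph on an ordered set $W$ in which each vertex has at most $d\le2\delta n$ rightward neighbours. Let $F$ be a rooted forest with $|W|+\theta n\le|F|\le n$. Then there are sets $C\subset U\subset V(F)$ with $|C|\le d$, and a bijection $\psi:U\to W$, such that the following hold.
\begin{enumerate}[label=\textbf{C\arabic*}]
\item\label{C1} If $u\in U\setminus C$, then all children of $u$ lie in $U$, and at most one lies in $C$. Their images lie to the left of $\psi(u)$ and are not $H$-adjacent to it.
\item\label{C2} At most $\theta n$ vertices outside $U\setminus C$ have a neighbour in $U\setminus C$.
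\end{enumerate}
\end{lemma}

The second key lemma needs a notion of fractional embedding, which we define relative to constants $\alpha$ and $\gamma$. Informally, each shrub will be placed by a random walk governed by the function $g$ below.

\begin{definition}
Let $G$ be a graph on a set $V$ of at most $n$ hosts. Let $F$ be a rooted forest with a splitting and an injection $\phi:Z(F)\to V$. A \emph{plan} for $F$ consists of a \emph{capacity} $c\ge\gamma n$ and a function $g:V\times V\to[0,\infty)$ such that the following hold. Here $r(u)$ and $r'(v)$ denote the row and column sums of $g$.
\begin{enumerate}[label=\textbf{D\arabic*}]
\item\label{D1} All row and column sums are at most $1$, and $e(F)\le(1-\gamma)c$. For each $z\in Z(F)$, the sum of $r$ over $N_G(\phi(z))$ is at least $c$.
\item\label{D2} $g(u,v)\le\min\{r(u),r'(v)\}/\gamma n$ for all $u,v$. If $p(F)>0$, then $g(u,v)=0$ whenever $uv\notin E(G)$.
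\item\label{D3} At most $4\alpha n$ hosts in $\phi(Z(F))$ have a non-zero row or column sum.
\end{enumerate}
The \emph{load} of the plan on $uv\in E(G)$ is $\lambda(u,v)+\lambda(v,u)$, where
\[
\lambda(u,v)=\frac{p(F)\,g(u,v)+\sh(\phi^{-1}(u))\,r(v)}{c},
\]
and the second term is zero if $u\notin\phi(Z(F))$.
\end{definition}

\begin{lemma}\label{round}
Let $1/n\ll\alpha\ll\gamma\ll1$. Let $G$ and $V$ be as above, and let $R$ be a set of $\gamma n$ further hosts. Take at most $n$ rooted forests $F$, each with at most $n$ vertices, a splitting, an injection $\phi_F:Z(F)\to V$ and a plan. Suppose that the maps $\phi_F$ embed the graphs $F[Z(F)]$ edge-disjointly, that the pinned vertices on each host have total weight at most $n$, and that each edge of $G$ has total load at most $1-\gamma$.

Then the maps $\phi_F$ extend to edge-disjoint embeddings in the complete graph on $V\cup R$. Each $Y(F)$ is mapped into $R$, each shrub vertex is mapped to a host with a non-zero row or column sum in its plan, and every newly used edge inside $V$ belongs to $G$.
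\end{lemma}

\subsection{Initial setup}
We may assume that $\eps$ is small. By halving $\eps$ and adding trees, we may also assume that $T_t$ is a path whenever $\eps n\le t<2\eps n$. Take constants
\[
1/n\ll\alpha\ll\gamma\ll\sigma\ll\delta\ll\theta\ll\rho\ll\kappa\ll\eta\ll\chi\ll\eps,
\]
and put $k=\kappa n$ and $s=\sigma n$. A tree $T$ is \emph{heavy} if some vertex is adjacent to at least $|T|-\eta n$ leaves, and \emph{light} otherwise. Let $P_1,\dots,P_k$ be the $k$ largest light trees, in decreasing order of size.

\medskip\noindent\textbf{The heavy trees.}
Order the hosts from left to right. Assign the leftmost hosts to the heavy trees larger than $P_k$, in decreasing order of size. Let $W$ be the set of these hosts and let $N=n-|W|$. For $v\in W$, let $T_v$ be its tree and let $k_v$ be the number of light trees larger than $T_v$. Put $W_i=\{v\in W:k_v\ge i\}$, which is a final segment of $W$. Then
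\begin{equation}\label{eq:sizes}
|P_i|=|W_i|+N-i+1,\qquad\text{and each $v\in W$ has exactly $e(T_v)+k_v$ hosts to its right.}
\end{equation}
By averaging, choose $k_0\in[\delta n,2\delta n]$ so that $W'=W_{k_0+s}$ satisfies $|W_{k_0}\setminus W'|\le2s/\delta$.

We call $P_i$ \emph{early} if $i\le k_0$, and \emph{middle} otherwise. The trees smaller than $P_k$ are \emph{late}. Their sizes run from $N-k$ down to $\eps n$. Because of the paths, $N\ge2\eps n-1$.

\medskip\noindent\textbf{The other hosts.}
Partition the $N$ hosts outside $W$ into sets $X$, $R$ and $M$, with $|X|=\chi n$ and $|R|=\gamma n$. There are at most $|M|-\eps n/2$ late trees. In $X$, choose disjoint sets $B_0,B_1,B_2$ with $|B_0|=\rho n$ and $|B_1|=|B_2|=\eta^2n$. Also choose disjoint sets $A_1,\dots,A_k\subset X\setminus B_0$ of size $5/\eta$, such that $A_i\cap B_j$ is a single host $b_{i,j}$ for $j=1,2$. Let
\[
A=A_1\cup\dots\cup A_k\qquad\text{and}\qquad X_0=B_0\cup A_1\cup\dots\cup A_{k_0},
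\]
so that $|X_0|\le2\rho n$.

\medskip\noindent\textbf{Splitting the trees.}
For each $i\le k$, take $S_i\subset P_i$ from Lemma~\ref{reserve}, and root $P_i$ at a connector of $S_i$. If $P_i$ is middle, extend $S_i$ to a subtree $S_i'$ with $|X|-s$ vertices. Obtain the \emph{middle forest} $F_i$ from $P_i$ by deleting the edges of $S_i'$ and then all isolated vertices, and root it at its vertices in $S'_i$. By~\eqref{eq:sizes},
\begin{equation}\label{eq:Fi}
e(F_i)=|W_i|+|M|+\gamma n+s-i+1 .
\end{equation}
Root the late trees arbitrarily. Using Lemma~\ref{split}, fix a splitting of each middle forest and each late tree.

Give $F_i$ capacity $c=e(F_i)+i/4$, and give a late tree $T$ capacity $c=|T|+4\rho n$. These capacities are at most $n$. For such a forest $F$ and for $z\in Z(F)$, define the \emph{masses}
\[
\mu(z)=\frac{w(z)}{(1-\gamma)c}\qquad\text{and}\qquad\mu_0(F)=\frac{p(F)}{(1-2\rho)c}.
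\]
The \emph{total mass} of $F$ is $\mu_0(F)+\sum_z\mu(z)$. By~\eqref{eq:weights}, every $\mu(z)$ is at most $1$, a late tree has total mass at most $1-\rho$, and $F_i$ has total mass at most $(1+3\rho)(1-i/5n)$. Summing over $k_0<i\le k$,
\begin{equation}\label{eq:gain}
\text{the middle forests together have mass at most }k-\kappa^2n/11 .
\end{equation}
The mass of a host is the sum of $\mu(z)$ over the pinned vertices placed on it. If this is at most $1$, then their weights sum to at most $n$, and so the host meets at most $\sqrt\alpha\,n$ edges between pinned vertices.

\subsection{Step I: Pinning the late trees}

\begin{claim}
The graphs $T[Z(T)]$, for the late trees $T$, can be embedded edge-disjointly in $M$ so that every host has mass at most $1$.
\end{claim}
\begin{proof}
Call a pinned vertex \emph{large} if its mass is at least $\eps/4$. A tree has at most $a=\lfloor4/\eps\rfloor$ large vertices. Round their masses up to multiples of $\eps\rho/4$. The rounded masses sum to at most $1$, and their sorted list has boundedly many possibilities. Divide the trees with each list into teams of $2^{a+2}$, allowing one incomplete team.

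Give each team $2^{a+2}$ hosts of its own, labelled modulo $2^{a+2}$. Put the $j$th large vertex of the $i$th tree on host $i+2^j$. Each host then has mass at most $1$. Two trees share at most one host, since a non-zero difference $2^j-2^{j'}$ determines $j$ and $j'$. So no edge is used twice.

Place the other pinned vertices of each tree in order of depth. The unused mass in $M$ is always at least $\eps n/2$, so at least $\eps n/4$ hosts have mass at most $1-\eps/4$. At most $3\alpha n+1$ of these are occupied by the same tree. At most $(a+1)\sqrt\alpha\,n$ are joined by a used edge to the host of a neighbour that is already placed. We choose any other.
\end{proof}

Let $J$ be the graph of edges used here, so that $\Delta(J)\le\sqrt\alpha\,n$.

A \emph{cluster} is a non-negative function on the hosts with sum $s$. Divide the late trees, in decreasing order of size, into consecutive \emph{column groups}. Make each group as long as possible subject to its pinned vertices having mass at most $s$ in total. For each group, take the function on $M$ that records where this mass lies. Increase it to a \emph{column cluster} by adding unused mass from $M$.

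Let $b(v)$ be the mass still unused at $v\in M$, so that $\sum_vb(v)\ge\eps n/3$. Put $f_*=sb/\sum_vb(v)$ and $y=\lfloor\sum_vb(v)/s\rfloor$, and take $y$ copies of $f_*$ as \emph{spare clusters}. The column and spare clusters together have value between $1/2$ and $1$ at each host of $M$, and have total at least $|M|-s$.

Finally, partition $M$ into $1/\rho$ \emph{parts} so that each of these clusters has sum $(\rho\pm\gamma)s$ on each part. A random partition does this with high probability.

\subsection{Step II: Embedding the early trees and part of each middle tree}
For $i=1,\dots,k$ in turn, we embed all of $P_i$ if it is early, and $P_i[V(S_i')\cup Z(F_i)]$ if it is middle. We also \emph{reserve} some edges inside $W$, each for its right endpoint. Let $H$ be the graph of all edges used or reserved so far, starting with $H=J$. Let $e_v$ be the number of edges reserved for $v$, and put $\omega=\sqrt\kappa\,n$. We maintain the following properties after $i-1$ trees, for each $i\le k+1$.

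\begin{enumerate}[label=\textbf{E\arabic*}]
\item\label{E1} For $v\in W$ and $m=\min\{i-1,k_0,k_v\}$, we have $e_v\le m$. The host $v$ has at most $m$ rightward $H$-edges inside $W$, and at most $m+e_v$ rightward $H$-edges in all.
\item\label{E2} Each edge of $H\setminus J$ lies inside $X$, $W$, $R$ or a part of $M$, or joins $X_0$ to a host outside $X$. Each host outside $X$ has at most $2\min\{i-1,k_0\}$ $H$-neighbours in $X$.
\item\label{E3} Each $x\in X$ has a \emph{side} $j\in\{1,2\}$ with $d_H(x,B_j)\le12\omega+2(i-1)$. Hosts in $B_j$ have side $j$.
\item\label{E4} The set $A_i\cup\dots\cup A_k$ is independent in $H$. Its hosts have degree at most $2(i-1)$ and have no $H$-neighbours outside $X$. For $i'\ge i$, all $H$-neighbours of $b_{i',j}$ lie in $B_{3-j}$.
\item\label{E5} The embedded vertices of the middle trees lie in $X$, and the pinned ones avoid $X_0$. Every host has mass at most $1$.
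\end{enumerate}

We now embed $P_i$. Throughout, $H$ is the graph before $P_i$ is embedded, and a host is \emph{empty} if it holds no vertex of $P_i$. Let $\tau=\theta n$ if $P_i$ is early, and $\tau=\omega$ otherwise. Call $x\in X$ \emph{busy} if $d_H(x,X)\ge\tau$. As $e(H[X])\le i|X|$, at most $\tau$ hosts are busy. No host in $A_i$ is busy.

Let $\ell$ be the number of leaves of $P_i$, and fix one of \ref{B1} and \ref{B2} that holds for $S_i$. In case \ref{B2}, let $\Lambda_1$ be the set of all leaves of $P_i$ in $S_i$, and let $\Lambda_2=\emptyset$. If $\Lambda_j\neq\emptyset$, let $u_j$ be a vertex with the most neighbours in $\Lambda_j$. \emph{Mark} these vertices $u_j$, the connectors of $S_i$ and, if $P_i$ is middle, the pinned vertices of mass at least $1/2$. At most $4/\eta$ vertices are marked. Put $u_j$ on $b_{i,j}$, and put the other marked vertices in $A_i\setminus(B_1\cup B_2)$. By \ref{E4}, the edges between them are available.

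\medskip\noindent\textbf{Covering the hosts outside $X$.}
This stage is only for early trees. By \eqref{eq:sizes} and \ref{E1}, Lemma~\ref{cover} applies to $W_i$, $H[W_i]$ and $P_i-V(S_i)$, with $d=i-1$. Embed $U\setminus C$ by $\psi$.

Apply Lemma~\ref{separator} to $P_i$ with $K=1/\theta$, starting from the connectors of $S_i$ and the vertices in \ref{C2}. This gives a set $U'$ of at most $6\theta n$ vertices. Each component of $P_i-U'$ lies inside $S_i$, lies inside $U\setminus C$, or is disjoint from both. Those of the last kind have no neighbours in $U\setminus C$, and have at least $|M\cup R|+\chi n/2$ vertices in total.

Every subgraph of $H[M\cup R]$ has average degree at most $2k_0+\sqrt\alpha\,n$. So each part of $M$, and also $R$, splits into at most $3k_0$ sets that are independent in $H$. Fill each of these sets exactly, using whole components of the last kind and then a pendant subset of one more component. The rest of that component is left for $X$. At most $3k_0(1/\rho+1)/\theta\le\theta n$ vertices are left over in this way, so the components do not run out.

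Call the vertices embedded outside $X$ \emph{outer}. Each has at most one child that is not outer. At most $7\theta n$ vertices that are not outer have an outer neighbour. By~\eqref{eq:sizes}, the number of vertices that are not outer is $|X|-(i-1)+|C|\le|X|$.

\medskip\noindent\textbf{Embedding the other vertices outside $S_i$.}
Process, in order of depth, the remaining vertices outside $S_i$ that are to be embedded in Step~II. Put each such vertex $z$ on an empty, non-busy host in $X\setminus(A\cup B_1\cup B_2)$. This host must not be $H$-adjacent to the host of any embedded neighbour of $z$ other than its outer children. Choose it in $B_0$ if $z$ has an outer neighbour, and outside $B_0$ otherwise. For a middle tree, also choose it to have mass below $1/2$.

If $z$ has $m$ outer children, then by \ref{E2} and averaging we can make its host $H$-adjacent to the hosts of at most $\theta m$ of them. We remove those children from their hosts. They are no longer outer and will be processed in their turn, and their old hosts become \emph{gaps}. This creates no gap unless $m\ge2$, and then at most $2\theta(m-1)$ gaps. So there are at most $2\theta\ell$ gaps in all.

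These choices are possible. At most $9\theta n$ vertices go to $B_0$, so at least $\rho n/2$ of its hosts are candidates each time. As $S_i$ is not yet embedded, at least $\eta n$ hosts in $X$ are empty, and our rules for the hosts outside $B_0$ exclude at most $3\eta^2n$ of them. The edges from connectors to their outer children are available by \ref{E4}. From now on,
\begin{equation}\label{eq:room}
\text{the empty hosts in $X$ and the unfilled gaps are at least as many as the vertices left to embed.}
\end{equation}

For each outer vertex $u\in U\setminus C$ with a child $z\in C$, reserve the edge $\psi(u)\psi(z)$ for $\psi(u)$. This edge is not in $H$, by \ref{C1}.

\medskip\noindent\textbf{Embedding $S_i$.}
The \emph{absorbers} are the leaves in $\Lambda_1\cup\Lambda_2$ in case \ref{B1}, and the central vertices of the paths in case \ref{B2}. We first use a few leaves and absorbers to cover the awkward hosts.

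Let $\Gamma_0$ be the set of gaps. Divide into two sets $\Gamma_1,\Gamma_2$ the empty hosts in $X$ that are busy, lie in $A$, or are $H$-adjacent to $b_{i,1}$ or $b_{i,2}$. A host $b_{i',j}$ with $i'>i$ goes into $\Gamma_{3-j}$, and any other host of side $j$ goes into $\Gamma_j$. Then $|\Gamma_1\cup\Gamma_2|\le2\omega$. Later we may add at most $2\tau$ hosts to each of $\Gamma_1$ and $\Gamma_2$. Write $\Lambda_0=\Lambda_1$, $u_0=u_1$ and $b_{i,0}=b_{i,1}$. By \ref{E2}--\ref{E4}, for $j\in\{0,1,2\}$,
\begin{equation}\label{eq:targets}
\text{each $x\in\Gamma_j$ has $d_H(x,B_j)\le|B_j|/100$ and is not $H$-adjacent to $b_{i,j}$.}
\end{equation}

We embed in order of depth the unmarked vertices of $S_i$ that are neither absorbers nor in $\Lambda_1$. A host in $X$ is \emph{admissible} for a vertex if it is empty, lies outside $\Gamma_1\cup\Gamma_2$, and is not $H$-adjacent to the host of an embedded neighbour. Unless we say otherwise, a vertex goes to an admissible host outside $B_0\cup B_1\cup B_2$. One exists by~\eqref{eq:room}, since at least $\eta n/70$ absorbers are kept to the end. Each time we use a set $B_j$ below, at least half of it is admissible. Indeed, $O(\omega/\eta)$ hosts are excluded from $B_1$ and $B_2$. The set $B_0$ is used only for early trees, and then $O(\theta n/\eta)$ hosts are excluded from it.

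We cover $\Gamma_0$, and in case \ref{B1} also $\Gamma_1$ and $\Gamma_2$, by leaves in the corresponding $\Lambda_j$. Put $m_0=|\Gamma_0|$ and $m_1=m_2=4\omega$. If $u_j$ has at least $2m_j$ leaves in $\Lambda_j$, then $\Gamma_j$ has no \emph{helpers}. Otherwise, choose as its helpers at most $m_j$ unmarked vertices that together have between $m_j$ and $3m_j$ leaves in $\Lambda_j$. For $j=1,2$, take the parents of $\Lambda_j$ that come last in our order. For $j=0$, avoid the helpers for $\Gamma_1$. This is possible because the marked vertices have at most $8m_j/\eta$ of these leaves, $m_0\le2\theta\ell$, and $\Lambda_j$ has the size given by Lemma~\ref{reserve}.

When the turn of a helper for $\Gamma_j$ comes, put it on an admissible host in $B_j$ that is $H$-adjacent to at most a third of the uncovered hosts of $\Gamma_j$. Such a host exists by~\eqref{eq:targets} and averaging. Put as many of its leaves as possible on the other uncovered hosts of $\Gamma_j$. If every helper uses all its leaves, then $\Gamma_j$ is covered. If one with $f$ leaves does not, then fewer than $f/2$ hosts of $\Gamma_j$ remain. In every case, $u_j$ can finish covering $\Gamma_j$ with at most half of its leaves, by~\eqref{eq:targets}. In particular, $u_1$ can finish both $\Gamma_0$ and $\Gamma_1$.

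\smallskip\emph{Case \ref{B1}.} For $j=1,2$, let $\Lambda_j'$ be $\Lambda_j$ without the leaves of the helpers for $\Gamma_j$. We enlarge $\Gamma_j$ just before its first helper is embedded, or, if it has none, just before $u_j$ covers it. By then all parents of $\Lambda'_j$ are embedded, on non-busy hosts. We add to $\Gamma_j$ each empty host in $X\setminus(\Gamma_1\cup\Gamma_2)$ that is $H$-adjacent to the hosts of the parents of more than half of $\Lambda_j'$. There are at most $2\tau$ of these. They are not busy and not $H$-adjacent to $b_{i,j}$, so \eqref{eq:targets} persists.

Once $\Gamma_0,\Gamma_1,\Gamma_2$ are covered, use~\eqref{eq:room} to choose disjoint sets $\Omega_1,\Omega_2$ of empty hosts in $X$, where $\Omega_j$ avoids $B_j$ and has one host for each unembedded leaf in $\Lambda_j$. We can do this as $|B_1|$ and $|B_2|$ are much smaller than $\eta n/70$. Each of these leaves can go to all but at most $\tau$ hosts of $\Omega_j$. Each host of $\Omega_j$ can take at least $|\Lambda_j'|/2-6\omega>\tau$ of the leaves. Hall's theorem now completes the embedding.

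\smallskip\emph{Case \ref{B2}.} Assign a different path to each $x\in\Gamma_j$, $j=1,2$. Put its central vertex on $x$ and, when their turns come, put its ends on admissible hosts in $B_j$. By~\eqref{eq:targets}, $x$ excludes only a hundredth of $B_j$. After $\Gamma_0$ is covered, embed the unused leaves of $\Lambda_1$ on admissible hosts outside $B_0\cup B_1\cup B_2$. Choose one empty host in $X$ for each remaining absorber. Each absorber is excluded from at most $2\tau$ of these hosts. Each of these hosts is not busy, so it is excluded for at most $\tau$ absorbers. Again Hall's theorem completes the embedding.

\medskip\noindent\textbf{Checking \ref{E1}--\ref{E5}.}
An early tree adds at most one rightward edge at each $v\in W_i$, apart from a possible edge to a child in $C$. That edge goes to $X$, and occurs exactly when an edge is reserved for $v$. This gives \ref{E1}. A host outside $X$ gains at most two edges to $X$, and they go to $B_0\cup A_i$. This gives \ref{E2}. Each host of $A_{i+1}\cup\dots\cup A_k$ lies in some $\Gamma_j$, $j\in\{1,2\}$, and receives an absorber whose neighbours lie in $B_j\setminus(A_{i+1}\cup\dots\cup A_k)$. This gives \ref{E4}. Property \ref{E5} holds by construction.

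For \ref{E3}, a host that is empty or holds an absorber gains at most two edges and keeps its side. Any other host $x\in X$ was not busy. If $x$ holds a parent of $\Lambda_j$ in case \ref{B1}, then $x\notin B_{3-j}$, and we give it side $j$. Otherwise it keeps its side, $j$ say. The set $B_j$ holds at most $4\omega+1$ non-absorbers, and $\Gamma_1\cup\Gamma_2$ holds at most $6\omega$ absorbers. The final matching gives $x$ at most one more neighbour in $B_j$. So $x$ now has at most $12\omega$ neighbours in $B_j$. This completes Step~II.

\subsection{Step III: Constructing the plans}
From now on, $H$ is the graph at the end of Step~II. Let $V=W'\cup M\cup X$. Let $G$ consist of the pairs in $M$ from different parts, the pairs between $M$ and $X\setminus X_0$, and the pairs in $V$ that meet $W'$ and are not in $H$. By \ref{E2}, we have $G\cap H\subset J$, and each host of $X\setminus X_0$ is $G$-adjacent to all of $W'\cup M$.

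\medskip\noindent\textbf{The staircase.}
Divide the unused mass of $X\setminus X_0$ into $q$ equal \emph{$X$-clusters}, leaving less than $s$ over. Then $\chi n/2\le qs\le\chi n$. List all the clusters as $f_1,\dots,f_L$. The $X$-clusters come first, then the spare clusters, and then the column clusters in reverse order, so that the first column group has $f_L$. For $i<j$, the \emph{cell} $(i,j)$ is the function $uv\mapsto f_i(u)f_j(v)+f_i(v)f_j(u)$. With $f=\sum_if_i\le1$, the cells sum to at most $f(u)f(v)$ at $uv$.

List the middle forests and then the late trees, in the order of the original sequence. Divide them into consecutive \emph{diagonal groups}, each as long as possible subject to $\sum\mu_0\le s$. Give these groups the \emph{diagonals} $d_0,d_0+1,\dots$, where $d_0=\lceil k_0/s\rceil+1$. Every group but the last has $\sum\mu_0>s-2$, and there are $O(1/\sigma)$ groups. So a forest with diagonal $d$ satisfies
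\begin{equation}\label{eq:diag}
ds\le k_0+3s+\sum_{F\text{ earlier in the list}}\mu_0(F).
\end{equation}

\medskip\noindent\textbf{Plans for the late trees.}
Let $T$ be a late tree with $t$ vertices, capacity $c$, diagonal $d$ and column cluster $f_h$. The quantity $(L-h)s$ exceeds the pinned mass of the earlier late trees by at most $O(1/\sigma)$. Also, $Ls$ is at least $N-|R|-|X_0|-2s$ minus the pinned mass of the middle forests. There are $N-k-t$ earlier late trees, each of total mass at most $1$. So \eqref{eq:gain} and \eqref{eq:diag} give
\[
(h-d)s\ge N-3\rho n-\Big(k-\frac{\kappa^2n}{11}\Big)-(N-k-t)\ge t+\frac{\kappa^2n}{12}.
\]
Therefore $m=\lceil c/((1-3\rho)s)\rceil$ satisfies
\begin{equation}\label{eq:stair}
m+d<h .
\end{equation}

Define $\pi(i)=i+d$ for $i\le m$, and then exchange the values $\pi(i)$ and $\pi(i+q)$ for each $i\le q-d$. This exchange ensures that $f_i$ and $f_{\pi(i)}$ are never both $X$-clusters. Let $g$ be the restriction to the edges of $G$ of
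\[
\frac1s\sum_{i\le m}f_i\otimes f_{\pi(i)}.
\]
The restriction removes at most a $(\rho+\gamma)$-fraction of each row and column. So the row sums over the $G$-neighbourhood of any host in $M$ total at least $(1-\rho-\gamma)^2ms\ge c$. Each entry is at most $2/s$ times its row sum and its column sum. Hence \ref{D1}--\ref{D3} hold.

\medskip\noindent\textbf{Plans for the middle forests.}
By~\eqref{eq:diag}, the diagonal $d$ of $F_i$ satisfies $ds\le1.1i$. In particular, $2d\le y$.

We first continue each such diagonal through $W'$, treating the diagonals in increasing order. We construct a function $g_d(v,u)$, for $v\in W'$ and $u\in W'\cup M$ to the right of $v$. Start with $a=f_{L-d+1}+\dots+f_L$, which has values in $[0,1]$ and sum $ds$. Process the hosts $v\in W'$ from right to left. Put $a'(u)=1$ if $vu\notin E(G)$, and $a'(u)=s\sum_{d'<d}g_{d'}(v,u)$ otherwise. By \ref{E1} and \ref{E2}, the sum of $a'$ is at most $k_0+(d-d_0)s\le(d-1)s$. So we can choose
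\[
0\le g_d(v,u)\le\frac{a(u)(1-a'(u))}{s}\qquad\text{with}\qquad\sum_ug_d(v,u)=1 .
\]
Subtract $g_d(v,\cdot)$ from $a$, and set $a(v)=1$. Then $a$ still has values in $[0,1]$ and sum $ds$. In the end, $s\sum_dg_d\le1$. The column sums of $g_d$ are at most $1$ on $W'$, and at most $f_{L-d+1}+\dots+f_L$ on $M$.

Now let $F_i$ have diagonal $d$, and put
\[
g^0=\frac1s\sum_{q<j\le L-d}f_j\otimes f_{j+d}+\frac d{2s}\,f_*\otimes f_* .
\]
As $f_{q+1}=\dots=f_{q+d}=f_*$, the row sum plus the column sum of $g^0$ equals $2f-(f_{L-d+1}+\dots+f_L)$ on $M$. Let $g^1$ be the restriction of $g^0/(1-\rho+\gamma)$ to the edges of $G$. Its row and column sums are between $1-3\gamma$ and $1$ times those of $g^0$. Let $g^2$ consist of the rows of $g_d$ indexed by $W_i\cap W'$. The plan for $F_i$ is the average $g$ of $g^1+g^2$ and its transpose.

The row sums of $g$ lie between $1/5$ and $1$ on $(W_i\cap W')\cup M$, and are zero elsewhere. Its entries are at most $3/s$. By~\eqref{eq:Fi} and the choice of $k_0$, their total is at least
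\[
|W_i\cap W'|+(1-3\gamma)\Big(|M|-s-\frac{ds}2\Big)\ge e(F_i)+i-0.55i-\frac{3s}\delta\ge e(F_i)+\frac i4=c .
\]
The pinned vertices of $F_i$ lie in $X\setminus X_0$, so \ref{D1}--\ref{D3} hold.

\begin{claim}
These plans put total load at most $1-\gamma$ on each edge of $G$.
\end{claim}
\begin{proof}
We use that $p(F)/c=(1-2\rho)\mu_0(F)$ and $\sh(z)/c\le(1-\gamma)\mu(z)$. Only middle forests load the edges meeting $W'$. Such an edge has load at most $(1-2\rho)s\sum_dg_d$ if it lies in $W'\cup M$, and at most $1-\gamma$ times the mass of its end in $X$ otherwise. Both bounds suffice.

Now consider edges inside $M\cup X$, and leave aside for the moment the pinned vertices of the middle forests. The remaining load is at most $1-\gamma$ times the sum of the following cells.
\begin{itemize}
\item The cells $(i,h)$ with $i\le m$ for some late tree with column cluster $f_h$, each taken once. These account for the pinned vertices of the late trees.
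\item The cells $(i,i+d)$ that occur in the plans of the group with diagonal $d$, each taken once.
\item At most $2q^2$ cells formed by an $X$-cluster and a spare cluster. These come from the exchanges in $\pi$.
\item At most $(2k/s)^2\le q^2$ cells formed by two spare clusters. These come from the terms $f_*\otimes f_*$.
\end{itemize}
No cell is of both the first and second kinds. To see this, suppose that $(i,h')$ is of the first kind for a late tree $T'$ with diagonal $d'$, and of the second kind for a forest $F$ with diagonal $d$. By~\eqref{eq:stair}, $d=h'-i>d'$. So $F$ comes after $T'$ and is a late tree, with column index $h\le h'$. But \eqref{eq:stair} for $F$ gives $h'=i+d<h$, a contradiction.

It remains to find unused cells for the last two kinds. The smallest tree has column index $h=q+y+1$ and has the largest diagonal $d$. By~\eqref{eq:stair}, $h-d>2e$, where $e=\lfloor\eps n/2s\rfloor\ge3q$. So no cell $(i,j)$ with $i\le e$ and $h-e\le j<h$ is of the first two kinds. These include $qe\ge2q^2$ cells formed by an $X$-cluster and a spare cluster, and $(e-q)e\ge q^2$ formed by two spare clusters.

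Thus the load considered so far is at most $(1-\gamma)f(u)f(v)$ on $uv$. If $u\in X$, the pinned vertices of the middle forests add at most $(1-\gamma)(1-f(u))$.
\end{proof}

\noindent\textbf{Plans for the stars.}
For each $v\in W'$, take a star with $e(T_v)-e_v$ leaves. Its centre is its only pinned vertex and is placed on $v$, and $Y=\emptyset$. For each rightward $G$-neighbour $u$ of $v$, let $r(u)$ be $1-\gamma$ minus the load so far on $vu$. Let $r$ be zero elsewhere.

By \eqref{eq:sizes} and \ref{E1}, $v$ has at least $e(T_v)-e_v+(k_v-k_0)-\gamma n$ rightward $G$-neighbours. Only the forests $F_i$ with $k_0<i\le k_v$ load the edges to them. By \eqref{eq:weights}, each of these contributes at most $e(F_i)/(e(F_i)+i/4)\le1-\delta/4$ in total. Since $k_v-k_0\ge s$,
\[
c:=\sum_ur(u)\ge e(T_v)-e_v+\frac{\delta s}4-2\gamma n\ge e(T_v)-e_v+\gamma n .
\]
So $g=r\otimes r/c$ is a plan with capacity $c$. It adds load at most $r(u)$ to $vu$, and no load elsewhere. The total load on each edge of $G$ is still at most $1-\gamma$.

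\subsection{Step IV: Completing the packing}
Apply Lemma~\ref{round} to the middle forests, the late trees and the stars. The new edges inside $V$ lie in $G\setminus J$. The new edges at $R$ do not meet $X_0$, as the stars have $Y=\emptyset$. So all new edges avoid $H$, and none lies inside $X$. The new vertices of each middle tree lie outside $X$. We have therefore packed all the trees except the $T_v$, $v\in W$.

Add to the star at each $v\in W'$ its $e_v$ reserved edges. A host $v\in W\setminus W'$ meets no new edge. So, by \eqref{eq:sizes} and \ref{E1}, it has at least $e(T_v)-e_v$ unused rightward edges as well as its $e_v$ reserved edges. We thus obtain edge-disjoint stars with $e(T_v)$ edges centred at the hosts $v\in W$. By~\eqref{eq:sizes}, each contains all but at most $2k$ hosts of $X$.

We replace these stars one at a time. Root $T_v$ at a vertex adjacent to at least $|T_v|-\eta n$ leaves, and put the root on $v$. Embed the at most $\eta n$ vertices other than the root and these leaves, in order of depth, on leaves of the star that lie in $X$. At most $kn+\eta n^2\le2\eta n^2$ edges inside $X$ are ever used, so at most $4\sqrt\eta\,n$ hosts meet $\sqrt\eta\,n$ or more of them. We avoid those hosts. Each step then excludes at most $2k+5\sqrt\eta\,n+\eta n<|X|$ hosts, so the embedding is possible. The remaining leaves of the star take the leaves at the root. This proves Theorem~\ref{main}, subject to the key lemmas.\qed

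\section{Covering an ordered set: proof of the first key lemma}\label{sec:cover}
In this section a \emph{clique} is an independent set of $H$. We first show that a forest can be divided between two cliques in roughly any proportion.

\begin{lemma}\label{two}
Let $0<\beta\ll1$ and $b=\lceil\beta m\rceil$. Let $Q$ and $Q'$ be disjoint cliques of size $m$, with at most $\beta^3m^2$ edges of $H$ between them. Let $F$ be a rooted forest, and let $x$ be an integer with $0\le x\le|F|\le m-5b$. Then $F$ has an increasing embedding in $Q\cup Q'$ that avoids $H$ and puts between $x$ and $x+4b$ vertices in $Q$.
\end{lemma}
\begin{proof}
Delete from each clique the $b$ hosts with the most $H$-neighbours in the other. Each remaining host has at most $\beta^2m$ such neighbours. Put $p=x+4b$ and $p'=|F|-x$, so that $p+p'\le m-b$.

Close the order into a cycle. Consider the $m-b$ arcs that begin and end in $Q$ and contain exactly $p$ hosts of $Q$. Each host of $Q'$ lies in $p-1$ of them, so one of them contains at most $p-1$ hosts of $Q'$. Choose the $p$ hosts of $Q$ in this arc and $p'$ hosts of $Q'$ outside it. From left to right, the chosen hosts form three blocks $L_1,L_2,L_3$, possibly empty, each inside one clique. Their total size is $|F|+4b$.

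By Lemma~\ref{pendant}, choose a pendant set $F_1$ with at most $1/\beta$ attachments and at most $\max\{|L_1|-b,0\}$ vertices, which is either all of $F$ or has at least $|L_1|-2b$ vertices. Choose $F_2$ in $F-F_1$ in the same way, using $L_2$. The rest, $F_3$, has at most $|L_3|$ vertices.

Embed $F_3$ in $L_3$, then $F_2$ in $L_2$, and then $F_1$ in $L_1$, each increasingly. In the last two steps, avoid the at most $\beta^{-1}\beta^2m\le b$ hosts that are $H$-adjacent to the images of the attachments. At most $p$ vertices go to $Q$ and at most $p'$ go to $Q'$, as required.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{cover}]
Take $\delta\ll\beta\ll\theta$. Colouring greedily from the right, partition $W$ into at most $d+1$ cliques. We fill them one at a time. Hosts are removed from their cliques when they are used, and empty cliques are dropped.

Along the way we \emph{discard} some vertices of $F$ and declare some to be \emph{dummies}. The vertices that are neither embedded nor discarded form disjoint subtrees, called \emph{jobs}, which are initially the components of $F$. We maintain the following.
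\begin{itemize}
\item A dummy has no children in its job.
\item Any other vertex of a job has all its children in that job, and at most one of them is a dummy.
\item The top vertex of a job is a root of $F$, or has a parent that is a dummy or has been discarded.
\end{itemize}
We will discard at most $\theta n/2$ vertices, so the jobs always contain at least as many vertices as there are unused hosts.

\smallskip\noindent\textbf{Making a cut.}
Suppose that at least two cliques remain. Let $Q$ be a smallest, of size $m$. We first arrange that the jobs of size at most $m$ have at least $m$ vertices in total. This is automatic if no job is larger than $m$.

Otherwise, take a deepest vertex $z$ of some job that has at least $m$ proper descendants in the job. Walk up from $z$ to the first vertex $z'$ with no dummy sibling in the job; possibly $z'=z$. Make $z'$ a dummy, and discard the other vertices of the walk. The subtrees hanging from the walk, including those at children of $z'$, become new jobs. Those at the children of $z$ have the required sizes.

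We make at most $d$ cuts, so there are at most $d$ dummies. Each vertex discarded in a cut has a dummy sibling, which then becomes a job on its own. So the cuts discard at most $d$ vertices in all.

\smallskip\noindent\textbf{Filling $Q$.}
Let $A$ be a largest job of size at most $m$, and put $x=m-|A|$ and $b=\lceil\beta m\rceil$. Add other jobs of size at most $m$ to an initially empty forest $B$ until $|B|\ge x$. Then $|B|<m$. Call $Q$ \emph{bad} if it sends more than $\beta^3|Q||Q'|$ edges of $H$ to every other remaining clique $Q'$.

If $Q$ is bad or $|B|\le x+5b$, fill $Q$ with an increasing embedding of $B$ and a pendant subset of $A$. Discard the other $|B|-x$ vertices of $A$.

Otherwise, some other clique has a subset $Q'$ of size $m$ that receives at most $\beta^3m^2$ edges of $H$ from $Q$. Discard $5b$ vertices of $B$ so that the rest is pendant, and embed the rest in $Q\cup Q'$ by Lemma~\ref{two}. Between $|A|-4b$ and $|A|$ hosts of $Q$ remain. Fill them with an increasing embedding of a pendant subset of $A$, and discard the rest of $A$.

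In either case the jobs we used disappear. We discard at most $9b$ vertices, or at most $m$ if $Q$ is bad.

\smallskip\noindent\textbf{The last clique.}
When one clique remains, Lemma~\ref{pendant} gives a pendant set of exactly its size in the union of the jobs, with at most $\log_2n+1$ attachments. Embed this set increasingly.

\smallskip
It remains to count the discarded vertices. Suppose that $Q$ is bad and the other cliques contain at least $\beta n$ hosts. Then $Q$ sends at least $\beta^4n|Q|$ edges to them. As $e(H)\le dn$, such cliques have total size at most $d/\beta^4\le\beta n$. Once the other cliques contain fewer than $\beta n$ hosts, at most $2\beta n$ hosts remain in all. So we discard at most $d+3\beta n+9\beta n+9(d+1)\le\theta n/2$ vertices.

Let $U$ be the set of embedded vertices, and let $C$ be the set of dummies in $U$. Then \ref{C1} holds by construction. A vertex outside $U\setminus C$ with a neighbour in it is a dummy, is discarded, or is an attachment in the last step. This gives \ref{C2}.
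\end{proof}

\section{Rounding the plans: proof of the second key lemma}\label{sec:round}
We would like to apply Corollary~\ref{nibble} to a hypergraph of possible placements of shrubs. The obstacle is a pinned vertex $z$ with many shrubs. For its forest, occupying a host $u$ is strongly correlated with using the edge $\phi(z)u$, which gives a large codegree. We therefore round these choices first.

\begin{proof}[Proof of Lemma~\ref{round}]
Put $\zeta=\alpha^{1/3}$ and $K=3\alpha^{-2}$. Implicit constants may depend on $\alpha$ and $\gamma$. By the weight condition, each host in $V$ meets at most $\sqrt\alpha\,n$ edges inside the sets $Z(F)\cup Y(F)$, and the pinned vertices on it have at most $n$ shrubs.

\smallskip\noindent\textbf{Embedding the sets $Y(F)$.}
Place their vertices in $R$ one at a time. For $y\in Y(F)$, avoid the hosts already occupied by $F$ and those joined by a used edge to the host of the pinned child of $y$. Also avoid the hosts whose vertices so far have total degree above $\sqrt\alpha\,n$. This excludes at most $2\alpha n+\sqrt\alpha\,n+2\sqrt\alpha\,n<|R|$ hosts. Afterwards, the vertices on each host of $R$ have total degree at most $2\sqrt\alpha\,n$.

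Delete from $G$ the edges already used. In the plan for $F$, set $g(u,v)=0$ if $uv$ is a used edge or meets $\phi_F(Z(F))$. By \ref{D2} and \ref{D3}, every row and column outside $\phi_F(Z(F))$ loses at most a $\zeta/2$-fraction of its sum. Redefine $r$ and $r'$ accordingly. The loads have not increased, we have $g(u,v)\le2\min\{r(u),r'(v)\}/\gamma n$, and the sums in \ref{D1} are at least $(1-\zeta)c$.

\smallskip\noindent\textbf{A fractional matching.}
Map each shrub to $V$ at random, as follows. Its top vertex goes to $u$ with probability proportional to $r(u)$. Here $u$ ranges over $N_G(\phi_F(z))$ if the parent $z$ is pinned, and over $V$ otherwise. Measure depth from the top of the shrub. A child of a vertex of even depth at $u$ goes to $v$ with probability $g(u,v)/r(u)$. A child of a vertex of odd depth at $v$ goes to $u$ with probability $g(u,v)/r'(v)$.

Each of these choices gives any one host probability at most $2/\gamma n$. By induction on depth, a vertex goes to $u$ with probability at most $r(u)/((1-\zeta)c)$ or $r'(u)/((1-\zeta)c)$, according to its parity. An edge of the shrub has its even end at $u$ and its odd end at $v$ with probability at most $g(u,v)/((1-\zeta)c)$.

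Call the map \emph{valid} if it is injective and its edges to $R$ are unused. It is valid with probability at least $1-\zeta$. If the parent of the shrub is pinned, this holds even given the image of the top vertex, since that vertex has no neighbour in $Y(F)$.

The \emph{resources} are the \emph{slots} $(F,u)$ with $u\in V$, the edges of $G$, and the edges between $V$ and $R$. Each valid map defines a hyperedge of size at most $K$. It consists of the shrub, the slots it occupies, and the edges it uses, including those to its neighbours in $Z(F)\cup Y(F)$. We call the latter its \emph{outer edges}. Weight the hyperedge by the probability of the map.

Each shrub has weight between $1-\zeta$ and $1$. Each slot has weight at most $(1-\gamma)/(1-\zeta)$ by \ref{D1}, and so does each edge of $G$ by the load condition. An edge between $V$ and $R$ has weight at most $4\sqrt\alpha/\gamma$. It suffices to find disjoint hyperedges covering all the shrubs.

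\smallskip\noindent\textbf{Ports.}
Call a pinned vertex $z$ of $F$ \emph{big} if $\sh(z)\ge\sqrt n$. A map that sends the top of a shrub at a big vertex $z$ to $u$ uses both $(F,u)$ and $\phi_F(z)u$. We call this pair of resources its \emph{port}. For a port $\pi$, let $x_\pi>0$ be the total weight of the maps with that port.

Fix a power of two $D$ with $K/\zeta\le D\le2K/\zeta$, and put $D'=(1+\gamma/2)D$. Round each number $D'x_\pi$ to an integer $m_\pi$, and multiply the weights of the maps with port $\pi$ by $m_\pi/(D'x_\pi)$. The weight of each shrub and each resource is an affine function of the $m_\pi$. The coefficients of any one $m_\pi$ in these functions sum to at most $K/D\le\zeta$. So, by Lemma~\ref{BF}, we can round so that each of these weights changes by at most $\zeta$. The port $\pi$ now has weight $m_\pi/D'$. We delete the ports and maps of weight zero.

The \emph{items} of a map are its shrub, its port if it has one, and its resources outside that port. The weight of an item is the total weight of the maps of which it is an item.

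\begin{claim}\label{codeg}
The maps sharing two given items have total weight $O(n^{-1/2})$.
\end{claim}
\begin{proof}
For the port $\pi$ given by $z$ and $u$, the original $x_\pi$ was at least $\sh(z)/2$ times the probability that a given shrub at $z$ has its top at $u$. The weights were multiplied by $O(1/x_\pi)$. So the maps of that shrub with top at $u$ now have weight $O(n^{-1/2})$. Consequently, the maps of a given shrub with prescribed images for $j\ge1$ of its vertices have weight $O(n^{1/2-j})$. For $j=1$ this improves to $O(1/n)$, unless the vertex is the top of a shrub at a big vertex.

This proves the claim if one item is a shrub. If both items are used as edges inside the shrub, they prescribe at least three vertices, and there are at most $n^2$ shrubs. Otherwise one item is a slot, a port or an outer edge, so only $O(n)$ shrubs are relevant. We are then done if two vertices are prescribed. The only remaining possibility is a slot and an outer edge at the same shrub vertex. These determine the forest and the other end of the outer edge. That end is not big, so it is adjacent to at most $\sqrt n$ shrubs, each contributing $O(1/n)$.
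\end{proof}

\noindent\textbf{Choosing the ports.}
Form a bipartite multigraph on the resources, with $m_\pi$ edges joining the two resources of each port $\pi$. For a resource $b$, let $x_b$ be the total weight of the ports containing it, and let $y_b$ be its weight as an item. Then $x_b+y_b\le1-\gamma+2\zeta$, so $b$ has degree $D'x_b\le D$.

Take the random matching $\mathcal M$ from Lemma~\ref{local}, with $\beta=\gamma/8$. A port is \emph{available} if one of its edges lies in $\mathcal M$. A resource is available if $\mathcal M$ does not cover it. Shrubs are always available. Distinct available items have no resource in common.

A port $\pi$ is available with probability at least $(1-\gamma/8)m_\pi/D\ge(1+\gamma/3)m_\pi/D'$. A resource $b$ is available with probability at least $1-(1+\gamma/2)x_b\ge y_b+\gamma/3$. Hence
\begin{equation}\label{eq:avail}
\text{each item other than a shrub has weight at most $1-\gamma/4$ times its probability of being available.}
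\end{equation}
Keep the maps whose items are all available, and divide the weight of each by the probability of this event. By Lemma~\ref{local}(i) and (iii), these probabilities are bounded below by a constant. So Claim~\ref{codeg} still holds for the new weights.

Fix an item $b$. The availability of each item depends on $O(1)$ of the independent variables in Lemma~\ref{local}(ii), and each variable affects $O(1)$ items. By Claim~\ref{codeg}, the maps containing $b$ and another item that shares a variable with $b$ contribute $O(n^{-1/2})$ to the old and new weights of $b$. By independence, the other maps contribute
\[
\frac{\mathbf 1[b\text{ is available}]}{\mathbb P(b\text{ is available})}\cdot\Sigma_b
\]
to the new weight. Here $\Sigma_b$ is the sum, over these maps, of the old weight times the indicator that the other items are available, divided by the probability that they are. The mean of $\Sigma_b$ is within $O(n^{-1/2})$ of the old weight of $b$.

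By Claim~\ref{codeg}, changing the $i$th variable changes $\Sigma_b$ by at most some $c_i=O(n^{-1/2})$. Since each map is affected by $O(1)$ variables, we can take $\sum_ic_i=O(1)$. Thus $\sum_ic_i^2=O(n^{-1/2})$. By McDiarmid's inequality and a union bound over the polynomially many items, there is an outcome in which every $\Sigma_b$ is within $n^{-1/10}$ of its mean.

For this outcome, every shrub has weight at least $1-3\zeta$. By~\eqref{eq:avail}, every other available item has weight at most $1-\gamma/5$. Every pair of items has weight $O(n^{-1/2})$. Apply Corollary~\ref{nibble} with $\beta=\gamma/10$ to the hypergraph on the available items, adding the weights of maps that have the same items. We obtain a valid map for every shrub, with no resource used twice. These maps complete the embeddings.
\end{proof}

\end{document}
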